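\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{thm1}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}

\title[Edge Statistics for Random-Field Surfaces]{Edge Statistics for Non-Crossing Random-Field Surfaces in Three Dimensions: The Airy Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

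\begin{document}

\begin{abstract}
We consider $N$ non-crossing elastic membranes over a bounded domain in $\R^3$, pinned along its boundary and subject to independent random forces. We show that, at every point of every Lipschitz domain, the top membranes converge to one isotropic random field, whose restriction to any line is the Airy line ensemble. In particular, the top membrane has GUE Tracy--Widom fluctuations. We also identify the limit shape and the bulk gap statistics, and we extend the edge limit to lattice surfaces with general disorder at any temperature. The proof compares the contact forces between the membranes with those of a stationary ensemble, which is solvable by Parisi--Sourlas dimensional reduction.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A random lozenge tiling can be read as a stack of non-crossing paths, the outermost of which trace its arctic boundary. Their fluctuations are described by the Airy line ensemble \cite{PS02,CH14}, whose top curve has the GUE Tracy--Widom law at each point. Aggarwal and Huang \cite{AH21} proved that this does not depend on the domain: the same limit appears at the regular points of the arctic boundary of every simply connected polygon that satisfies a technical condition. They later characterized the limit by its Gibbs property and parabolic shape \cite{AH23}. The planar theory has since advanced considerably. For example, Airy limits have been obtained for alternating sign matrices \cite{Lia26} and at rough--smooth boundaries \cite{CDF26}.

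In all of these results the members of the stack are curves. Far less is known when they are surfaces over a domain of higher dimension, where no determinantal formula is available. Integer-valued non-crossing surfaces in three or more dimensions can localize \cite{AGP26}, and simulations of a three-dimensional ice model find an arctic surface whose fluctuations are not Tracy--Widom \cite{Can26}.

In this paper we show that Airy statistics do govern a stack of three-dimensional surfaces, and do so universally, when the surfaces are placed in a quenched random field. Each member of the stack is a random-field surface in the sense of \cite{DHP23}: it has a quadratic elastic energy and feels an independent random force at each point. The surfaces interact only by not crossing. An informal version of our results is as follows.

\begin{thm1}[Theorems \ref{shape}--\ref{lattice} below]
Consider $N$ non-crossing membranes over a bounded Lipschitz domain $D\subset\R^3$, pinned to zero on $\partial D$ and driven by independent white noises. The top membrane approximates $2\sqrt N a$, where $-\Delta a=a^{-3}$. Around any point of $D$, after centering by the mean and rescaling space by $N^{1/3}$ and height by $N^{1/6}$, the top membranes converge to a stationary, rotation invariant field on $\R^3$ that does not depend on $D$. The restriction of this field to any line is the Airy line ensemble. In smooth domains the same limit holds on the lattice, for any disorder law with finite moments and at any temperature.
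\end{thm1}

We call the limit the \emph{Airy field}. To our knowledge, this is the first Tracy--Widom limit for the edge of a stack of surfaces of dimension greater than one. The result is weaker than that of \cite{AH21} in two respects. We center by the mean of the top membrane, which we compute only to leading order, and we prove convergence of finite-dimensional distributions rather than locally uniform convergence. We also treat only zero boundary data.

The reason to expect a one-dimensional object here is the dimensional reduction of Parisi and Sourlas \cite{PS79}. It asserts that the ground state of a random-field model in dimension $d+2$, restricted to a $d$-dimensional subspace, has the law of the pure model at positive temperature. Rigorous versions were given in \cite{KLP84,ADG20} and, for hard-core gases, in \cite{BI03}. We deduce from \cite{ADG20} that in a slab, or in all of $\R^3$ with a mass term, our membranes restrict on suitable lines to eigenvalues of a Hermitian Gaussian process. This identity uses translation invariance in two directions, and it fails in bounded domains. Already for one membrane over the unit ball, the variance at the center is $2/3$, while the Brownian bridge along a diameter has variance $1$. In a general domain we have no formula for the model, and most of the paper is devoted to this case.

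We now outline the proof. As in \cite{AH21}, we compare with a solvable model whose curvature matches at the given point. There the comparison is between heights, and it requires a nearly optimal concentration estimate around the limit shape. We instead compare the \emph{contact measures}, which are the forces that adjacent membranes exert on each other. For these a law of large numbers with no rate is enough, for three reasons. First, an energy inequality identifies the limit shape and shows that, at most points, the bulk gaps agree with those of the stationary model driven by the same noise. Second, an $L^1$ inequality bounds the excess contact force on the top membranes by the total error in the gaps, which carries this information from the bulk to the edge. Third, contact measures are monotone in the domain, so translating the domain turns a statement about most points into one about every point. Together these give convergence of the top gaps. It remains to exclude a random shift common to all membranes, which we do by a variance bound for the sum of the top $j$ heights.

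Several of these tools have precedents. The energy argument follows the oscillating test function method of homogenization \cite{Tar09}, and the $L^1$ inequality is in the spirit of \cite{Kat72,BS73}. Monotonicity of gaps was proven for competing Brownian particles in \cite{Sar19} and for non-intersecting bridges in \cite{AH23}. Log-concavity was used to bound the increments of line ensembles in \cite{Wu24}. The deterministic $N$-membranes problem was studied in \cite{CV85,SY19}, and a single reflected elliptic equation with white noise in \cite{NT95}.

Section \ref{s:results} states our results. Section \ref{s:edge} constructs the Airy field and proves the edge limit, assuming a contact estimate and a concentration estimate. These are proven in Sections \ref{s:contact} and \ref{s:conc}. Section \ref{s:lattice} treats lattice surfaces. The appendices contain the deterministic theory and the dimensional reduction.

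\subsection*{Notation}
We write $B_r(x)$ for a ball in $\R^3$ and $B_r=B_r(0)$. The symbol $|\cdot|$ denotes the Euclidean norm of a vector, the volume of a set, or the total variation of a measure. Differential inequalities are meant in the sense of distributions. An event holds \emph{with overwhelming probability} if its complement has probability $O(N^{-K})$ for every $K$. Constants $C$ never depend on $N$.

\section{Results}\label{s:results}

\subsection{Membrane Ensembles}

A \emph{geometry} is a pair $(\Omega,m)$ of one of three types: a bounded Lipschitz open set $\Omega\subset\R^3$ with $m=0$; a slab $\Sigma_L=(0,L)\times\R^2$, or a translate of one, with $m\ge0$; or $\Omega=\R^3$ with $m>0$. Set $\cL=m^2-\Delta$. A function is \emph{tempered} if it is $O(e^{\varepsilon|x|})$ for every $\varepsilon>0$.

\begin{definition}\label{ensemble}
Let $w:\overline\Omega\to\R^N$ be continuous and tempered, with $w_1\ge\dots\ge w_N$ on $\partial\Omega$. The \emph{ensemble with free field $w$} is the continuous tempered function $u:\overline\Omega\to\R^N$, equal to $w$ on $\partial\Omega$, such that the \emph{gaps} $g_k=u_k-u_{k+1}$ are nonnegative and
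\[
\cL u_i=\cL w_i+\nu_i-\nu_{i-1}\quad\text{in }\Omega .
\]
Here $\nu_0=\nu_N=0$, and for $1\le k<N$ the \emph{contact measure} $\nu_k$ is a nonnegative Radon measure on $\Omega$ that vanishes on $\{g_k>0\}$. We call $\cL w_i$ the \emph{force} on the $i$-th membrane, and we set $S_k=u_1+\dots+u_k$.
\end{definition}

The ensemble exists and is unique, by Lemma \ref{basic}. For a bounded domain and smooth forces $f_i$, these are the Euler--Lagrange conditions for minimizing $\sum_i\int(\frac12|\nabla u_i|^2-f_iu_i)$ over ordered functions.

Let $\xi_1,\xi_2,\dots$ be independent white noises on $\R^3$, normalized by $\E\,\xi_i(\varphi)^2=8\pi\int\varphi^2$. In any geometry, the solution of $\cL w_i=\xi_i$ with zero boundary values is almost surely continuous and tempered. We denote the resulting ensemble by $u^\Omega$ when $m=0$, and by $u^{(b)}$ when $\Omega=\R^3$ and $m=b^{-2}$. Gaps and contact measures carry the same superscripts. All of these ensembles are driven by the same noises. By uniqueness, $u^{(b)}$ commutes with Euclidean motions of the noise. Moreover, if $u$ has geometry $(\Omega,m)$, then
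\begin{equation}\label{scaling}
\ell^{-1/2}u(x+\ell\,\cdot)\ \text{ has geometry }\big(\ell^{-1}(\Omega-x),\ell m\big)\text{ and noises }\ell^{3/2}\xi_i(x+\ell\,\cdot).
\end{equation}
The rescaled noises have the same law as the original ones.

\subsection{Limit Shapes and Arctic Boundaries}

Fix a bounded Lipschitz domain $D$. Let $a=a_D$ be the positive solution of
\begin{equation}\label{aeq}
-\Delta a=a^{-3}\quad\text{in }D,\qquad a=0\quad\text{on }\partial D .
\end{equation}
It is smooth in $D$ and continuous on $\overline D$. For smooth domains this is \cite{CRT77}. The general case follows by exhaustion, since the maximum principle gives uniqueness, monotonicity in $D$, and the bound $a_D\le\sqrt2\,\tau_D^{1/4}$. Here $\tau_D$ solves $-\Delta\tau_D=1$ with zero boundary values.

A \emph{GUE spectrum} is a vector $\lambda_1>\dots>\lambda_N$ with density proportional to $e^{-|\lambda|^2/2}\prod_{i<j}(\lambda_i-\lambda_j)^2$.

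\begin{thm}\label{shape}
Fix $x_0\in D$. There is a coupling of $u=u^D$ with a GUE spectrum $\lambda$ such that
\[
\E\max_i\big|u_i(x_0)-a(x_0)\lambda_i\big|+\E\sum_{k=1}^{N-1}\big|g_k(x_0)-a(x_0)(\lambda_k-\lambda_{k+1})\big|=o(\sqrt N).
\]
\end{thm}

So the heights at $x_0$ follow a semicircle law, and the graphs of $\pm2\sqrt Na$ form the arctic boundary. The average error per gap is $o(N^{-1/2})$, which is smaller than a typical gap. Hence the empirical distribution of the bulk gaps is asymptotically that of the GUE.

\subsection{Edge Statistics Results}

The \emph{Airy line ensemble} is the stationary family of ordered continuous curves that is determinantal with the extended Airy kernel \cite{PS02,CH14}. Our first result on the edge extends it to $\R^3$. Set
\[
A^N_i=u_i^{(N^{1/6})}-2N^{2/3}.
\]

\begin{thm}\label{field}
For each $i$, the field $A_i^N$ converges to a continuous field $\cA_i$, in $L^1(\Prob)$ at each point and locally uniformly in probability. The \emph{Airy field} $\cA=(\cA_1\ge\cA_2\ge\cdots)$ is a function of the noises that commutes with Euclidean motions. It solves
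\[
-\Delta\cA_i+2=\xi_i+\nu_i-\nu_{i-1},\qquad \nu_0=0,
\]
for nonnegative measures $\nu_i$ carried by $\{\cA_i=\cA_{i+1}\}$. For any $x\in\R^3$ and unit vector $e$, the process $t\mapsto\cA(x+te)$ is the Airy line ensemble.
\end{thm}

In particular, $\cA_1(0)$ has the GUE Tracy--Widom law. The following is our main result.

\begin{thm}\label{main}
Let $D\subset\R^3$ be a bounded Lipschitz domain, let $u=u^D$, and fix $x_0\in D$. Set $\ell=a(x_0)^2N^{-1/3}$ and
\[
U_i^N(y)=\ell^{-1/2}\big(u_i(x_0+\ell y)-\E u_1(x_0+\ell y)\big).
\]
Let $\cA$ be the Airy field of the noises $\ell^{3/2}\xi_i(x_0+\ell\,\cdot)$. Then for any $i\ge1$ and $R>0$,
\[
\lim_{N\to\infty}\ \sup_{|y|\le R}\E\big|U^N_i(y)-\cA_i(y)+\E\cA_1(0)\big|=0 .
\]
In particular, $N^{1/6}(u_1(x_0)-\E u_1(x_0))/a(x_0)$ converges in law to a centered GUE Tracy--Widom variable.
\end{thm}

\begin{rem}
Each $\cA_i(y)$ can be approximated in $L^1$ by functions of the noises in a bounded set. So the limits at distinct points $x_0$ are independent.
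\end{rem}

Our last result removes the Gaussian assumption and allows thermal fluctuations. Let $\eta_i(x)$, for $i\ge1$ and $x\in\Z^3$, be independent and identically distributed, with mean zero, variance one, and all moments finite. Let $\Lambda=LD\cap\Z^3$. For functions $\phi:\Z^3\to\R^N$ that vanish off $\Lambda$ and satisfy $\phi_1\ge\dots\ge\phi_N$, set
\[
H(\phi)=\frac12\sum_{x\sim y}|\phi(x)-\phi(y)|^2-\sum_{x}\sum_{i=1}^N\eta_i(x)\phi_i(x),
\]
where the first sum is over edges. Given $\eta$ and $\beta\in(0,\infty]$, sample $\phi$ with density proportional to $e^{-\beta H}$. For $\beta=\infty$ this means that $\phi$ is the minimizer.

\begin{thm}\label{lattice}
Let $D$ be smooth, and fix $\beta$ and the law of $\eta$. If $L\to\infty$ and $N\le L^{1/200}$, then $\phi$ can be coupled with $u^D$ so that, with probability tending to one,
\[
\max_{x\in\Lambda}\max_i\Big|\sqrt{8\pi/L}\,\phi_i(x)-u_i^D(x/L)\Big|\le L^{-1/200}.
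\]
\end{thm}

The error is at most $N^{-1}$. So if $N\to\infty$, the rescaled top lattice surfaces converge to the Airy field in finite-dimensional distributions, with the centering and scaling of Theorem \ref{main}.

\section{Convergence of Edge Statistics}\label{s:edge}

\subsection{Comparison Principles}

Let $(\sR z)_k=2z_k-z_{k-1}-z_{k+1}$ for $1\le k<N$, with $z_0=z_N=0$. The inverse of $\sR$ has entries $\psi_{kj}=\min(k,j)(N-\max(k,j))/N\in(0,k]$. The vector $\psi_k=k(N-k)/2$ satisfies $\sR\psi=1$. The next two lemmas are proven in Appendix \ref{a:pen}.

\begin{lem}\label{basic}
The ensemble of Definition \ref{ensemble} exists and is unique. If $\Omega$ is bounded, with Green operator $G$, then the following hold.
\begin{enumerate}
\item Two ensembles satisfy $\max_i\|u_i-u_i'\|_\infty\le N^2\max_i\|w_i-w_i'\|_\infty$.
\item Each $S_k(x)$ is a convex function of $w$.
\item Add $h_i\in C_c^\infty(\Omega)$ to the $i$-th force. If $h_1+\dots+h_k\ge0$ for all $k\le N$, then no $S_k$ decreases. If $h_1\ge0$ and the other $h_i$ vanish, then $S_k$ increases by at most $Gh_1$.
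\item If $\Omega$ is smooth and $w=Gf$ with $f$ bounded, then $\nu_k$ has density at most $N^2\max_i\|f_i\|_\infty$.
\end{enumerate}
\end{lem}

\begin{lem}\label{two}
Let $u,u'$ be ensembles of $N$ membranes with geometries $(\Omega,m)$ and $(\Omega',m')$, where $m\le m'$. Suppose their forces agree on an open set $O\subset\Omega\cap\Omega'$. Then $v=u-u'$ lies in $H^1_{\mathrm{loc}}(O)$, and on $O$ we have
\begin{align}
(\nu_k-\nu_k')_+&\le(\Delta-m^2)\sum_j\psi_{kj}\,(g_j'-g_j)_+,\label{kato}\\
\tfrac12\Delta|v|^2&\ge|\nabla v|^2+m^2|v|^2-(m'^2-m^2)\,u'\cdot v,\label{energy}\\
(\Delta-m^2)|v|&\ge-(m'^2-m^2)|u'|.\label{norm}
\end{align}
\end{lem}

\begin{cor}\label{mono}
If $\Omega'\subset\Omega$ and $\Omega'$ is bounded, then $g_k^{\Omega'}\le g_k^\Omega$ and $\nu_k^{\Omega'}\ge\nu_k^\Omega$ on $\Omega'$. This remains true if the same bounded force is added in both ensembles. Similarly, if $b'\le b$, then $g_k^{(b')}\le g_k^{(b)}$ and $\nu_k^{(b')}\ge\nu_k^{(b)}$.
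\end{cor}

\begin{proof}
By \eqref{kato}, the nonnegative function $\sum_j\psi_{kj}(g_j'-g_j)_+$ is a subsolution of $\cL$. It vanishes on $\partial\Omega'$ in the first case, and it is tempered on $\R^3$ in the second. So it is zero by the maximum principle. Then \eqref{kato} gives $\nu_k\le\nu_k'$.
\end{proof}

We also compare heights. In the next lemma the two ensembles may have different sizes, and their membranes may be relabeled by a shift.

\begin{lem}\label{height}
Let $u,u'$ be ensembles defined on a bounded open set $O$, let $\varphi$ be continuous on $\overline O$, and set $v_i=u_i-u_i'-\varphi$. Suppose for $p\le i\le q$ that $v_i\le0$ on $\partial O$ and
\[
\Delta v_i\ge(\nu_i'-\nu_{i-1}')-(\nu_i-\nu_{i-1})\quad\text{in }O .
\]
Suppose also that $\nu'_{p-1}=0$ and that $\nu_q$ vanishes on $\{v_q>0\}$. Then $v_i\le0$ on $O$ for $p\le i\le q$.
\end{lem}

\begin{proof}
Otherwise, for small $\varepsilon>0$, the functions $v_i^\varepsilon=v_i+\varepsilon(|x|^2-\sup_O|\cdot|^2)$ attain a positive maximum over $i\in[p,q]$ at some $x\in O$. Let $[r,s]\subset[p,q]$ be a maximal block of consecutive indices attaining it at $x$. If $s<q$, then $g_s(x)>g_s'(x)\ge0$, so $\nu_s=0$ near $x$. If $s=q$, the same holds by hypothesis. Likewise $\nu'_{r-1}=0$ near $x$. Hence $\Delta\sum_{i=r}^sv_i^\varepsilon\ge6\varepsilon$ near $x$, which is impossible at a maximum.
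\end{proof}

In particular, in a bounded domain, removing the top membrane raises all the others, and removing the bottom membrane lowers them.

\subsection{Solvable Ensembles}

Let $\lambda(t)$ be the stationary Dyson Brownian motion
\begin{equation}\label{dbm}
d\lambda_i=\Big(-\lambda_i+\sum_{j\ne i}\frac2{\lambda_i-\lambda_j}\Big)dt+\sqrt2\,dB_i ,
\end{equation}
whose one-time law is that of a GUE spectrum. The \emph{$N$-watermelon} on $[0,L]$ consists of $N$ Brownian bridges of variance $2$ from $0$ to $0$, conditioned not to intersect. At time $t$ it has the law of $a_L(t)\lambda$, where
\begin{equation}\label{aL}
a_L(t)^2=2t(L-t)/L\le L/2,\qquad -a_L''=a_L^{-3}.
\end{equation}
The following is proven in Appendix \ref{a:dr}.

\begin{prop}\label{dr}
\begin{enumerate}
\item Along any line parameterized by arclength $t$, the ensemble $u^{(b)}$ has the law of $b\lambda(t/b^2)$.
\item Add a constant force $F\ge0$ to the top membrane of $u^{\Sigma_L}$. Along any segment $[0,L]\times\{z\}$, the resulting ensemble has the law of the $N$-watermelon $X$ reweighted by $\exp(\frac F2\int_0^LX_1)$.
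\item For each of these processes, the centered increment of any curve between times $s$ and $t$ is sub-Gaussian with variance parameter $2|t-s|$.
\end{enumerate}
\end{prop}

Let $\gamma_i=\E\lambda_i$. We use the following facts about the GUE.
\begin{itemize}
\item[(G1)] We have $\E|\lambda|^2=N^2$. The semicircle law holds, $\lambda_1/\sqrt N\to2$, and bulk hole probabilities converge to those of the sine process \cite{AGZ10}.
\item[(G2)] The curves $N^{1/6}(\lambda_i(tN^{-1/3})-2\sqrt N)$ converge to the Airy line ensemble \cite{Joh03,CH14}.
\item[(G3)] For fixed $\varepsilon>0$, with overwhelming probability we have $|N^{1/6}(\lambda_i-2\sqrt N)+(3\pi i/2)^{2/3}|\le N^\varepsilon i^{-1/3}$ for all $i\le N^{1/10}$ \cite{EYY12}.
\item[(G4)] The number of Airy points above $-T$ has mean $\frac2{3\pi}T^{3/2}+O(1)$ and variance $O(\log T)$ \cite{Sos00}.
\end{itemize}
The law of $\lambda$ is a log-concave perturbation of the standard Gaussian, so $\E|\lambda-\gamma|^2\le N$ by \cite{BL76}. Each $\lambda_i$ is log-concave, and for log-concave variables convergence in law implies convergence of all moments. So moments converge in (G1) and (G2). In the same way, (G4) and Chebyshev's inequality show that the $j$-th Airy point $\mathfrak a_j$ satisfies
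\begin{equation}\label{airyj}
\mathfrak a_j+(3\pi j/2)^{2/3}\to0\quad\text{in }L^2\text{ as }j\to\infty.
\end{equation}

We record two consequences of Proposition \ref{dr}. Summing the equations for the top $k$ membranes and using stationarity gives
\begin{equation}\label{pressure}
\E\nu_k^{(b)}=b^{-3}(\gamma_1+\dots+\gamma_k)\,dx .
\end{equation}
Next, any bounded $\Omega$ lies in a slab. So by Corollary \ref{mono} and \eqref{aL}, for $i<j$ and uniformly in $x\in\Omega$,
\begin{equation}\label{slab}
u_i^\Omega(x)-u_j^\Omega(x)\ \text{ is stochastically dominated by }\ C_\Omega(\lambda_i-\lambda_j).
\end{equation}

\subsection{Construction of the Airy Field}

The idea of trapping an ensemble by a solvable one of slightly different curvature is taken from \cite[Section 3]{AH21}.

\begin{proof}[Proof of Theorem \ref{field}]
For $s\ge1$ let $A_i^{N,s}=u_i^{(sN^{1/6})}-2sN^{2/3}$. At each point it has the law of $sA_i^N$, and
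\begin{equation}\label{Aeq}
-\Delta A_i^{N,s}=\xi_i-2s^{-3}-s^{-4}N^{-2/3}A_i^{N,s}+\nu_i-\nu_{i-1}.
\end{equation}
Let $M$ be large and $N,N'\in[M,2M]$. Set $\epsilon=1/100$, $n=\lceil M^{6\epsilon}\rceil$, $s=1+M^{-5\epsilon}$ and $R=M^{5\epsilon}$. Apply (G3) on a grid of mesh $M^{-1}$, and control the oscillation between grid points by Proposition \ref{dr}(3) and chaining. With overwhelming probability, for all $i\le n$ and throughout $\overline{B_R}$, we obtain
\[
\big|A_i^{N'}-A_i^{N,s}\big|\le3M^\epsilon i^{-1/3}+3M^{-\epsilon},\qquad |A_i^{N'}|+|A_i^{N,s}|\le CM^{4\epsilon}.
\]
On this event consider $v_i=A_i^{N'}-A_i^{N,s}-10M^{-\epsilon}-\frac12(s-1)|x|^2$. Then $v_n<0$ on $B_R$, and $v_i<0$ on $\partial B_R$ for all $i\le n$. By \eqref{Aeq}, apart from the contact terms, $\Delta v_i$ equals
\[
2-2s^{-3}-3(s-1)+O(M^{4\epsilon-2/3})>0 .
\]
On $\{v_{n-1}>0\}$ the $(n-1)$-th gap of $A^{N'}$ is positive, since $v_n<0$. So Lemma \ref{height} applies with $[p,q]=[1,n-1]$.

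Fix $i$ and let $Y=A_i^{N,s}(0)+10M^{-\epsilon}$. We have shown that $A_i^{N'}(0)\le Y$ with overwhelming probability. Taking $N'=N$ shows the same for $A_i^N(0)$. Second moments are bounded, so
\[
\E\big(A_i^{N'}(0)-A_i^N(0)\big)_+\le\E\big(Y-A_i^N(0)\big)+O(M^{-1})\le C_iM^{-\epsilon}.
\]
Exchanging $N$ and $N'$ and summing over dyadic $M$ shows that $A_i^N(0)$ is Cauchy in $L^1$. By stationarity the same holds at every point.

Proposition \ref{dr}(3) and Kolmogorov's criterion give tightness in $C(\R^3)$, so the convergence is locally uniform in probability. Equivariance passes to the limit. So does \eqref{Aeq}, since it expresses each $\nu_k$ through $A_1^N+\dots+A_k^N$. The limiting measure vanishes where the limiting gap is positive. The last claim follows from Proposition \ref{dr}(1) and (G2).
\end{proof}

\subsection{Contact and Concentration Estimates}

We now state the two estimates behind Theorem \ref{main}. In both, $D$ is a bounded Lipschitz domain.

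\begin{prop}\label{contact}
Fix $x_0\in D$, $k\ge1$ and $\delta>0$, and let $b=a(x_0)$. There exists $r>0$ such that, for all large $N$ and all Borel sets $E\subset B_r(x_0)$,
\[
\E\big|\nu_k^D-\nu_k^{(b)}\big|(E)\le\delta\sqrt N\,|E| .
\]
\end{prop}

\begin{prop}\label{conc}
There is a constant $C=C(D)$ such that, for every $j\ge1$,
\[
\limsup_{N\to\infty}\ \sup_{x\in D}N^{1/3}\Var S_j^D(x)\le Cj^{4/3}.
\]
\end{prop}

\subsection{Proof of Theorem \ref{main}}

It suffices to consider an arbitrary bounded sequence $y=y_N$. Rescale as in \eqref{scaling} around $x_0+\ell y_N$, which becomes the origin. Write $u,g,\nu$ for the rescaled quantities of $u^D$, and $u',g',\nu'$ for those of $u^{(b)}$, where $b=a(x_0)$. Then $u'_i=A_i^N+2N^{2/3}$, with $A^N$ built from the rescaled noises.

\begin{lem}\label{gaps}
For each $k$, we have $\E|g_k(0)-g_k'(0)|\to0$.
\end{lem}

\begin{proof}
Let $d=g_k-g_k'$, and fix large $r$ and $R\ge2r$. By \eqref{slab} and (G2), for large $N$ we have $\E d(y)^2\le C$ on $\overline{B_R}$, where $C$ does not depend on $R$. So it is enough to show that $d(0)\to0$ in probability. We have
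\[
-\Delta d=\sigma,\qquad\text{where }\ \sigma=(\sR(\nu-\nu'))_k+N^{-2/3}g_k' .
\]
By Proposition \ref{contact}, the measures $\E|\nu_k-\nu_k'|$ and $\E|\sigma|$ have densities tending to zero uniformly on $B_R$. Write $d=h+G_R\sigma$, where $h$ is harmonic and $G_R$ is the Green operator of $B_R$. Then
\[
\E|G_R\sigma(0)|\to0,\qquad \E|\sigma|(B_R)\to0,\qquad \E\osc_{B_r}h\le Cr/R,
\]
where the last bound follows from the Poisson formula.

Let $\zeta$ be the minimum of the measures $\nu_k$ and $\nu_k'$, restricted to $B_r$. Both gaps vanish $\zeta$-almost everywhere, so $\int d\,d\zeta=0$. Hence, on the event $\zeta(B_r)\ge1$,
\begin{equation}\label{d0}
|d(0)|\le|G_R\sigma(0)|+\osc_{B_r}h+|\sigma|(B_R)\sup_{B_R}G_R\nu_k' .
\end{equation}
With $T=A_1^N+\dots+A_k^N$, equation \eqref{Aeq} gives
\[
\nu_k'=2k-\Delta T+N^{-2/3}T-(\xi_1+\dots+\xi_k).
\]
Since $T$ is tight in $C(\overline{B_R})$, the supremum in \eqref{d0} is tight. Now test this identity against $\chi(\cdot/r)$, where $0\le\chi\le1$ is a fixed bump function in $B_1$. It shows that $\nu_k'(B_r)$ is at least $cr^3$, up to an error of $L^1$ norm at most $Cr^{3/2}+o(1)$. Since $\zeta(B_r)\ge\nu_k'(B_r)-|\nu_k-\nu_k'|(B_r)$, we get $\Prob(\zeta(B_r)<1)\le Cr^{-3/2}+o(1)$. So for any $\varepsilon>0$,
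\[
\limsup_{N\to\infty}\Prob\big(|d(0)|>\varepsilon\big)\le Cr^{-3/2}+\frac{Cr}{\varepsilon R}.
\]
Let $R\to\infty$ and then $r\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $j\ge i$, and evaluate all functions at the origin. We have
\[
u_i-\E u_1=\Big(u_i-\frac{S_j}j\Big)-\E\Big(u_1-\frac{S_j}j\Big)+\frac{S_j-\E S_j}j ,
\]
and similarly for $u'$. The first two terms involve only the gaps $g_1,\dots,g_{j-1}$. By Lemma \ref{gaps} they are asymptotically the same for $u$ and $u'$. For the last term we use Proposition \ref{conc} for $u$, and Minkowski's inequality and (G2) for $u'$. This gives
\[
\limsup_{N\to\infty}\E\big|(u_i-\E u_1)-(A_i^N-\E A_1^N)\big|\le Cj^{-1/3}+\frac1j\sum_{l=1}^j(\Var\mathfrak a_l)^{1/2}.
\]
By \eqref{airyj}, the right side tends to zero as $j\to\infty$. Theorem \ref{field} completes the proof.
\end{proof}

\section{Proof of the Contact Estimate}\label{s:contact}

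In Sections \ref{s:ls} and \ref{s:avg} we fix a smooth bounded open set $O$, and write $u=u^O$, $a=a_O$ and $\tau=\tau_O$. On $\R^N$ we use the inner product $\langle v,v'\rangle=N^{-2}v\cdot v'$ and its norm $\|\cdot\|$. Thus $\|\gamma\|\to1$, and at every point
\begin{equation}\label{ub}
\E\|u^{(b)}\|^2=b^2,\qquad\E\|u^{(b)}-b\gamma\|^2\le b^2/N .
\end{equation}

\subsection{The Limit Shape}\label{s:ls}

\begin{prop}\label{hom}
We have $\int_O\E\|u-a\gamma\|^2\to0$. Moreover, for $b>0$ and nonnegative $\chi\in C_c^\infty(O)$,
\begin{equation}\label{grad}
\limsup_{N\to\infty}\int\chi\,\E\big\|\nabla(u-u^{(b)})-\gamma\nabla a\big\|^2\le\int\chi\,(a-b)(b^{-3}-a^{-3}).
\end{equation}
\end{prop}

\begin{proof}
Let $v=u-u^{(b)}$. By \eqref{norm}, $\Delta\|v\|\ge-b^{-4}\|u^{(b)}\|$ in $O$, and $\|v\|=\|u^{(b)}\|$ on $\partial O$. The maximum principle, Minkowski's inequality and \eqref{ub} give $(\E\|u(x)\|^2)^{1/2}\le2b+b^{-3}\tau(x)$. Choosing $b=\tau(x)^{1/4}$, we find
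\begin{equation}\label{apriori}
\E\|u\|^2\le9\tau^{1/2}.
\end{equation}
So any subsequence has a further subsequence along which $\Phi_N=\E\|u\|^2$ and $\Psi_N=\E\langle u,\gamma\rangle$ have weak-$*$ limits $\Phi,\Psi\in L^\infty(O)$. Since
\[
-\Delta\Psi_N=N^{-2}\sum_k(\gamma_k-\gamma_{k+1})\E\nu_k\ge0,
\]
the distribution $\Delta\Psi$ is a Radon measure. Let $Z=\Phi-2a\Psi+a^2$, which is the weak-$*$ limit of $\E\|u-a\gamma\|^2$. Then $0\le Z\le C\tau^{1/2}$.

Now let $b>0$ be arbitrary. Expanding the square and applying \eqref{energy} gives
\[
\E\|\nabla v-\gamma\nabla a\|^2\le\tfrac12\Delta\E\|v\|^2+b^{-4}\E\langle u^{(b)},v\rangle-2\nabla a\cdot\nabla\Psi_N+\|\gamma\|^2|\nabla a|^2 .
\]
By \eqref{ub}, the right side converges as a distribution to
\[
T_b=\tfrac12\Delta\Phi-b\Delta\Psi+b^{-3}(\Psi-b)-2\nabla a\cdot\nabla\Psi+|\nabla a|^2 .
\]
In particular $T_b\ge0$. Computing $\Delta Z$ with \eqref{aeq}, we can rewrite this as
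\begin{equation}\label{Tb}
T_b=\tfrac12\Delta Z+(a-b)\Delta\Psi+b^{-3}(\Psi-b)-a^{-3}(\Psi-a).
\end{equation}
Split a nonnegative test function by a partition of unity of mesh $\rho$. On each piece use $T_b\ge0$ with $b$ equal to a value of $a$ on that piece. The last three terms of \eqref{Tb} contribute $O(\rho)$ in total. Letting $\rho\to0$ gives $\Delta Z\ge0$.

Since $0\le Z\le C\tau^{1/2}$ and $\tau$ vanishes on $\partial O$, we conclude that $Z=0$. This proves the first claim. It also gives $\Psi=a$, so \eqref{Tb} becomes $T_b=(a-b)(b^{-3}-a^{-3})$. This proves \eqref{grad}.
\end{proof}

\begin{cor}\label{means}
For fixed $i$ and $k$, we have $N^{-1/2}\E u_i\to2a$ in $L^1(O)$, and $N^{-1/2}\E\nu_k\to2ka^{-3}$ vaguely.
\end{cor}

\begin{proof}
Fix $q\in(0,1)$. By Proposition \ref{hom}, the average of $N^{-1/2}(\E u_j-a\gamma_j)$ over $j\le qN$ tends to zero in $L^1(O)$. By \eqref{slab}, replacing each index $j$ by $i$ changes this average by at most $CN^{-1/2}(\gamma_1-\gamma_{\lceil qN\rceil})$. By (G1), this tends to zero as $N\to\infty$ and then $q\to0$. The second claim follows because $\E\nu_k=-\Delta\E S_k$ is a nonnegative measure.
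\end{proof}

\subsection{From Gradients to Contact Measures}\label{s:avg}

Proposition \ref{hom} shows that $g_k-g_k^{(b)}$ is nearly constant on the microscopic scale $N^{-1}$. To bound this constant from below, we use that $g_k^{(b)}$ is often small.

\begin{lem}\label{small}
The quantity
\[
\vartheta(T)=\limsup_{N\to\infty}N^{-1/2}\sum_{k=1}^{N-1}\E\min_{0\le t\le T/N}\big(\lambda_k(t)-\lambda_{k+1}(t)\big)
\]
tends to zero as $T\to\infty$.
\end{lem}

\begin{proof}
Let $y_k(t)=\sqrt N(\lambda_k-\lambda_{k+1})(t/N)$, so that $\sum_k\E y_k\le CN$. By \eqref{dbm}, $y_k$ has quadratic variation $4\,dt$ and drift at most $4/y_k$. So $y_k^{-2}$ has drift at least $4y_k^{-4}$. Let $\mathcal E_k$ be the event that $y_k>\varepsilon$ on $[0,T]$. Stopping when $y_k$ reaches $\varepsilon$ gives
\[
4\,\E\Big[\mathbf 1_{\mathcal E_k}\int_0^Ty_k^{-4}\Big]\le\varepsilon^{-2}.
\]
If the average of $y_k$ on $[0,T]$ is at most $K'$, then the integral is at least $TK'^{-4}$ by Jensen's inequality. Hence $\Prob(\mathcal E_k)\le\E y_k/K'+K'^4/(4\varepsilon^2T)$. So for any $K$,
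\[
\vartheta(T)\le\varepsilon+K\Big(\frac C{K'}+\frac{K'^4}{4\varepsilon^2T}\Big)+\limsup_{N\to\infty}\frac1N\sum_k\E\big[y_k(0)\mathbf 1_{y_k(0)>K}\big].
\]
The expression under the limit superior is $N^{-1/2}$ times the expected total length of the gaps longer than $KN^{-1/2}$. This length is at most twice the measure of the set of $x\in[\lambda_N,\lambda_1]$ for which $(x,x+\frac12KN^{-1/2})$ contains no eigenvalue. By (G1) and dominated convergence, the last term therefore tends to zero as $K\to\infty$. Let $T\to\infty$, $K'\to\infty$, $K\to\infty$ and $\varepsilon\to0$, in this order.
\end{proof}

\begin{prop}\label{avg}
Let $\overline{B_{3r}(x_0)}\subset O$, and suppose $a\ge b_0>0$ on this ball. Then for fixed $k$,
\[
\int_{B_{3r}(x_0)}\sum_{j}\E\big(g_j^{(b_0)}-g_j\big)_+=o(\sqrt N),\qquad\E\big(\nu_k-\nu_k^{(b_0)}\big)_+\big(B_{2r}(x_0)\big)=o(\sqrt N).
\]
\end{prop}

\begin{proof}
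Cover the ball by cubes of a grid of small mesh $\rho$. On such a cube $Q$, let $b\ge b_0$ be the value of $a$ at a point of $Q\cap B_{3r}(x_0)$. Let $e$ be a coordinate vector. For almost every $x\in Q$, the functions $g_j^{(b)}-g_j$ are absolutely continuous along $x+[0,b^2T/N]e$. Since $g_j\ge0$ and $g_j^{(b_0)}\le g_j^{(b)}$,
\[
\big(g_j^{(b_0)}-g_j\big)_+(x)\le\min_{0\le t\le b^2T/N}g_j^{(b)}(x+te)+\int_0^{b^2T/N}\big|\nabla(g_j-g_j^{(b)})\big|(x+te)\,dt .
\]
By the Cauchy--Schwarz inequality,
\[
\sum_j\big|\nabla(g_j-g_j^{(b)})\big|\le2N^{3/2}\big\|\nabla(u-u^{(b)})-\gamma\nabla a\big\|+C\sqrt N .
\]
Take $\chi$ in \eqref{grad} to be a cutoff equal to one on a neighborhood of $Q$ and supported in $3Q$. The right side of \eqref{grad} is then at most $C\rho^2|Q|$. Together with Proposition \ref{dr}(1), this gives
\[
\limsup_{N\to\infty}N^{-1/2}\int_Q\sum_j\E\big(g_j^{(b_0)}-g_j\big)_+\le C|Q|\big(\vartheta(T)+T\rho\big).
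\]
Sum over $Q$, and let $\rho\to0$ and then $T\to\infty$. This proves the first claim.

For the second, test \eqref{kato}, with $u'=u^{(b_0)}$, against a nonnegative cutoff that equals one on $B_{2r}(x_0)$ and is supported in $B_{3r}(x_0)$. Since $\psi_{kj}\le k$, the first claim applies.
\end{proof}

\subsection{Proofs of Proposition \ref{contact} and Theorem \ref{shape}}

Let $b=a_D(x_0)$, fix $\delta\in(0,b/2)$, and set $b_0=b-\delta$. Choose smooth open sets $D^-\Subset D\Subset D^+$ with $|a_{D^\pm}(x_0)-b|<\delta$. This is possible because $a_{D^+}-a_{D^-}$ is nonnegative and subharmonic in $D^-$, and so is at most $\sqrt2\sup_{\partial D^-}\tau_{D^+}^{1/4}$. By the exterior cone condition for $D$, this bound tends to zero as $D^\pm$ approach $D$.

Next choose $r>0$ so that $\overline{B_{3r}(x_0)}\subset D^-$, so that $|a_{D^\pm}-b|<\delta$ on this ball, and so that
\[
D^-+z\subset D\subset D^++z\qquad\text{for }|z|\le r .
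\]
Let $\varrho$ be a smooth probability density supported in $B_r$. The pair $(u^{D^\pm+z},u^{(b_0)})$ has the law of the translate by $z$ of $(u^{D^\pm},u^{(b_0)})$. We apply Corollary \ref{mono} for each $z$, and then average against $\varrho$.

\begin{proof}[Proof of Proposition \ref{contact}]
For $E\subset B_r(x_0)$, Proposition \ref{avg} gives
\[
\E\big(\nu_k^D-\nu_k^{(b_0)}\big)_+(E)\le\int\varrho(z)\,\E\big(\nu_k^{D^-}-\nu_k^{(b_0)}\big)_+(E-z)\,dz\le\|\varrho\|_\infty|E|\cdot o(\sqrt N).
\]
The measure $\nu_k^{(b_0)}-\nu_k^{(b)}$ is nonnegative, and by \eqref{pressure} its mean has density at most $C\delta\sqrt N$. So $\mu=\nu_k^D-\nu_k^{(b)}$ satisfies $\E\mu_+(E)\le C\delta\sqrt N|E|$ for large $N$. In the other direction, Corollary \ref{means} gives
\[
\E\nu_k^D(E)\ge\int_E\varrho*\E\nu_k^{D^+}\ge\big(2kb^{-3}-C\delta\big)\sqrt N|E|
\]
for large $N$, uniformly in $E$. By \eqref{pressure}, $\E\mu(E)\ge-C\delta\sqrt N|E|$. Since $|\mu|=2\mu_+-\mu$, and $C$ depends only on $k$ and $b$, the proposition follows.
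\end{proof}

\begin{proof}[Proof of Theorem \ref{shape}]
Take $\lambda=b^{-1}u^{(b)}(x_0)$. The same averaging and Proposition \ref{avg} give
\[
\sum_j\E\big(g_j^{(b)}-g_j^D\big)_+(x_0)\le\delta(\gamma_1-\gamma_N)+\varrho*\sum_j\E\big(g_j^{(b_0)}-g_j^{D^-}\big)_+(x_0)\le C\delta\sqrt N .
\]
By symmetry $\E u_N=-\E u_1$ in any domain. So Corollary \ref{means} gives
\[
\sum_j\E g_j^D(x_0)\le2\,\varrho*\E u_1^{D^+}(x_0)\le\sum_j\E g_j^{(b)}(x_0)+C\delta\sqrt N .
\]
Since $\delta$ is arbitrary, these two bounds show that $\sum_j\E|g_j^D-g_j^{(b)}|(x_0)=o(\sqrt N)$. The heights are determined by the gaps and by $S_N/N$. In both ensembles the latter is a centered Gaussian of variance $O(1/N)$, so the bound on the heights follows.
\end{proof}

\section{Proof of the Concentration Estimate}\label{s:conc}

We will bound $\Var S_j$ by the response of $S_j$ to a constant force on the top membrane. Assume $\overline D\subset\Sigma_L$, and set $F=\frac13(L/2)^{-3/2}\sqrt N$. Let $\widetilde u$ be the ensemble obtained from $u=u^D$ by adding the force $F$ to the top membrane. The next lemma shows that this force is too weak to detach it.

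\begin{lem}\label{top}
For large $N$, we have $\E\widetilde g_1(x)\le CN^{-1/6}$ uniformly in $x\in D$.
\end{lem}

\begin{proof}
By Corollary \ref{mono} and Proposition \ref{dr}(2), it suffices to bound $\E(\widetilde X_1-\widetilde X_2)(t_0)$ for $t_0\in(0,L)$, where $\widetilde X$ is the reweighted watermelon. We use the monotone couplings for non-intersecting bridges \cite{CH14}, in the form that allows linear area tilts \cite{CIW19}. They state that the curves increase stochastically with their endpoints, floor, ceiling and upward tilts. Coinciding endpoints are treated as limits of separated ones.

These couplings give two comparisons. First, $\widetilde X_2$ dominates the second curve of the unweighted watermelon. Second, $\widetilde X_2$ is dominated by the top curve $Y$ of the $(N-1)$-watermelon. Given the lower curves, $\widetilde X_1$ is a tilted bridge conditioned to stay above $\widetilde X_2$. So $\widetilde X_1$ is dominated by a tilted bridge conditioned to stay above $Y$.

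By \eqref{aL}, $(\E Y)''\le-3F$ for large $N$. Hence $Y\le f$ on $[0,L]$, where
\[
f(t)=\E Y(t_0)+M+(\E Y)'(t_0)(t-t_0)-F(t-t_0)^2,\qquad M=\sup_t\Big(Y(t)-\E Y(t)-\frac F2(t-t_0)^2\Big).
\]
We have $\E|Y(t_0)-\E Y(t_0)|\le CN^{-1/6}$ by (G2). By Proposition \ref{dr}(3) and chaining, the supremum of the centered increments of $Y$ over $|t-t_0|\le r$ is sub-Gaussian at scale $\sqrt r$. Summing over dyadic $r\ge F^{-2/3}$ gives $\E M\le CN^{-1/6}$.

Now raise the floor and both endpoints of the tilted bridge to $f$. By the Cameron--Martin formula and $f''=-2F$, its height $y$ above $f$ is a Brownian excursion reweighted by $\exp(-\frac F2\int y)$. This is dominated by the stationary Ferrari--Spohn diffusion with the same tilt \cite{FS05}, whose mean is $CF^{-1/3}$ by scaling. So $\E\widetilde X_1(t_0)\le\E Y(t_0)+CN^{-1/6}$. Finally, $\E Y(t_0)-\E\widetilde X_2(t_0)\le CN^{-1/6}$ by the first comparison, \eqref{aL} and (G2).
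\end{proof}

\begin{proof}[Proof of Proposition \ref{conc}]
Fix $x\in D$. By Lemma \ref{basic}(1), $S_j(x)$ is a Lipschitz function of the Gaussian free solution $w$. So it almost surely has a derivative $\Gamma\in L^2(D;\R^N)$ with respect to the forces, and the Gaussian Poincar\'e inequality \cite[Chapter 5]{Bog98} gives
\[
\Var S_j(x)\le8\pi\,\E\sum_i\int\Gamma_i^2 .
\]
By Lemma \ref{basic}(3), $G(x,\cdot)\ge\Gamma_1\ge\dots\ge\Gamma_N\ge0$. Adding a common force $h$ to all membranes shifts each of them by $Gh$, so $\sum_i\Gamma_i=jG(x,\cdot)$. Let $T=\int\Gamma_1$. Since $G(x,y)\le(4\pi|x-y|)^{-1}$, splitting the integral at $|x-y|=r$ gives
\[
\sum_i\int\Gamma_i^2\le j\int G(x,y)\Gamma_1(y)\,dy\le\frac j{4\pi}\Big(r+\frac Tr\Big).
\]
Taking $r=\sqrt T$, we obtain
\begin{equation}\label{varT}
\Var S_j(x)\le4j\sqrt{\E T}.
\end{equation}

By convexity, $FT\le\widetilde S_j(x)-S_j(x)$. Removing the top membrane from $\widetilde u$ raises the others, and it leaves a copy of the ensemble with $N-1$ membranes. Adding a bottom membrane to that copy raises them further. So $\E\widetilde u_i\le\E u_{i-1}$ for $i\ge2$. Writing $\widetilde u_1=\widetilde g_1+\widetilde u_2$, we deduce
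\[
F\,\E T\le\E\widetilde g_1(x)+\E\big(u_1(x)-u_j(x)\big)\le Cj^{2/3}N^{-1/6}
\]
for large $N$, by Lemma \ref{top}, \eqref{slab}, (G2) and \eqref{airyj}. Thus $\E T\le Cj^{2/3}N^{-2/3}$, and \eqref{varT} completes the proof.
\end{proof}

\section{Lattice Surfaces}\label{s:lattice}

In this section we prove Theorem \ref{lattice}. Let $h=1/L$ and $D_h=D\cap h\Z^3$. Let $\Delta_h$ be the rescaled lattice Laplacian, and $G_h$ the Dirichlet inverse of $-\Delta_h$ on $D_h$. Set $f=\sqrt{8\pi}\,h^{-3/2}\eta(\cdot/h)$. We regard lattice functions as constant on the cells of side $h$ around the sites.

Call $v$ a \emph{$\delta$-solution} if $v_i=G_h(f_i+p_i-p_{i-1})$, where $p_0=p_N=0$ and $p_k\ge0$, if all gaps of $v$ are at least $-\delta$, and if the $k$-th gap is at most $\delta$ wherever $p_k>0$.

\begin{lem}\label{dsol}
Any two $\delta$-solutions $v,v'$ differ by at most $N^2\delta$.
\end{lem}

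\begin{proof}
Let $z_k=\sum_{i\le k}(v_i-v_i')$, so that $z_0=z_N=0$. Suppose $z_k-3\delta\psi_k$ has a positive maximum at $(k,x)$. There $(\sR z)_k\ge3\delta$, so the $k$-th gap of $v$ is at least $2\delta$ and $p_k(x)=0$. Hence $\Delta_hz_k(x)\ge0$, and all neighbors of $x$ are maximizers too. Iterating, we reach a site outside $D_h$, which is a contradiction. So $|z_k|\le3\delta\psi_k$ by symmetry, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lattice}]
We show that both $\sqrt{8\pi h}\,\phi(\cdot/h)$ and $u^D$ are close to $\delta$-solutions, with $\delta=Ch^{1/60}$.

\emph{The lattice surfaces.} For $\beta=\infty$, the optimality conditions say that the rescaled minimizer is a $0$-solution. For $\beta<\infty$, condition on $\eta$, and let $\overline\phi$ be the thermal mean. The law of $\phi$ is a Gaussian conditioned on a convex set, and the Green function of $\Z^3$ is bounded. So by \cite{BL76}, each $\phi_i(x)-\overline\phi_i(x)$ is sub-Gaussian with bounded variance parameter. In particular, all of them are at most $\log L$ in absolute value with probability tending to one. Integration by parts gives
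\[
-\Delta_1\overline\phi_i=\eta_i+\beta^{-1}(q_i-q_{i-1})\quad\text{on }\Lambda,
\]
where $q_k(x)$ is the density at $0$ of the $k$-th gap at $x$.

Suppose this gap has mean $t\ge\log L$. Its density is log-concave, and it exceeds $1/(2t)$ somewhere in $[t/2,3t/2]$. So it is at least $\min(q_k(x),1/(2t))$ on $[0,t/2]$, an interval of probability at most $e^{-ct^2}$. Hence $q_k(x)\le e^{-c\log^2L}$ for large $L$. Deleting all such terms changes $\overline\phi$ by at most $1$. After rescaling, this produces a $C\sqrt h\log L$-solution.

\emph{Green function estimates.} Let $\mathcal G$ be the kernel of $G$ or of $G_h$ with pole at $x$, extended by zero. The function $\min(\mathcal G,s)$ has Dirichlet energy at most $s$. Also $\|(\mathcal G-s)_+\|_2^2\le C/s$, since $\mathcal G(y)\le C/|x-y|$. Taking $s=(|z|+h)^{-1}$ gives
\begin{equation}\label{transl}
\|\mathcal G(\cdot+z)-\mathcal G\|_2^2\le C(|z|+h).
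\end{equation}
Let $\varphi$ be bounded, and let $\varphi^*$ denote its cell averages. By \eqref{transl}, mollifying $\varphi$ at scale $r=h^{2/5}$ changes $G\varphi$ and $G_h\varphi^*$ by at most $C\sqrt r\|\varphi\|_\infty$. For the mollified function, Schauder estimates and the discrete maximum principle bound the discretization error by $Chr^{-2}\|\varphi\|_\infty$. Thus, on $D_h$,
\begin{equation}\label{disc}
|G_h\varphi^*-G\varphi|\le Ch^{1/5}\|\varphi\|_\infty .
\end{equation}

\emph{The continuum surfaces.} Partition space into cubes of side $\rho\asymp h^{1/20}$ that are unions of cells. Let $\overline f$ and $\overline\xi$ be the averages of $f$ and $\xi$ over these cubes. By the Berry--Esseen theorem in the Wasserstein distance, we can couple them so that $\E|\overline f_i-\overline\xi_i|\le Ch^{3/2}\rho^{-3}$ on each cube. By \eqref{transl}, the sums $G_h(f_i-\overline f_i)$ and the Gaussian fields $G(\xi_i-\overline\xi_i)$ have variance at most $C\rho$ at each point. The increments of the latter have variance at most $C|x-x'|$, by $H^2$ regularity and the Sobolev embedding. By high moment bounds, chaining and a union bound, with probability tending to one we have, everywhere on $D$ and for all $i$,
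\[
|\overline f_i-\overline\xi_i|\le h^{1/2},\qquad|\overline\xi_i|\le\rho^{-2},\qquad|G_h(f_i-\overline f_i)|+|G(\xi_i-\overline\xi_i)|\le\rho^{1/3}.
\]

Let $\overline u$ be the ensemble in $D$ with forces $\overline\xi$ and zero boundary values. By Lemma \ref{basic}(1), it is within $N^2\rho^{1/3}$ of $u^D$. By Lemma \ref{basic}(4), its contact densities are at most $N^2\rho^{-2}$, so $\overline u$ has Lipschitz constant at most $CN^2\rho^{-2}$. Let $p_k$ be the cell averages of these densities, and set $v_i=G_h(f_i+p_i-p_{i-1})$. By \eqref{disc},
\[
|v_i-\overline u_i|\le C\big(\rho^{1/3}+h^{1/2}+h^{1/5}N^2\rho^{-2}\big)\le Ch^{1/60}.
\]
If $p_k(x)>0$, then the $k$-th gap of $\overline u$ vanishes somewhere in the cell of $x$. So $v$ is a $Ch^{1/60}$-solution. By Lemma \ref{dsol}, the total error is at most $CN^2h^{1/60}\le Ch^{1/150}$, which is less than $h^{1/200}$ for small $h$.
\end{proof}

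\appendix

\section{Proofs of Lemmas \ref{basic} and \ref{two}}\label{a:pen}

We use \emph{weights} $\omega\ge1$ with $\cL\omega\ge0$. For bounded $\Omega$ take $\omega=1$. For small $c>0$, take $\omega=2\cos(\sqrt2cx_1)\cosh(cx_2)\cosh(cx_3)$ on $\Sigma_L$, and $\omega=\prod_j\cosh(cx_j)$ on $\R^3$. Subtracting $\varepsilon\omega$ shows that the maximum principle for $\cL$ holds for tempered functions.

We also use Kato's inequality in the following form. If $v$ is vector-valued with continuous Laplacian, $\Phi$ is convex, and $p(x)$ is a measurable choice of subgradient of $\Phi$ at $v(x)$, then $\Delta\Phi(v)\ge p\cdot\Delta v$. To see this, average $\Phi(v(y))-\Phi(v(x))\ge p(x)\cdot(v(y)-v(x))$ over $y\in B_r(x)$, divide by $r^2$, and let $r\to0$.

\subsection{The Penalized System}

Fix a smooth, convex, nonincreasing function $\fp$ with bounded derivative, which vanishes exactly on $[0,\infty)$. For $\kappa>0$ consider the system
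\begin{equation}\label{pen}
\cL V_k=\nu_k:=\kappa\fp(g_k),\qquad g_k=w_k-w_{k+1}+(\sR V)_k,\qquad V_k|_{\partial\Omega}=0,
\end{equation}
with $V_0=V_N=0$. Set $u_i=w_i+V_i-V_{i-1}$, $W_k=w_1+\dots+w_k$ and $S_k=W_k+V_k$.

For large $K$, the map $V\mapsto(\cL+K)^{-1}(KV+\kappa\fp(g))$ is order preserving. Its iterates from $V=0$ increase. For every weight they stay below $C\psi_k\omega$, where $C$ is chosen so that this function has nonnegative gaps. So they converge to a tempered solution of \eqref{pen}, which we denote by $V^\kappa$.

Call $S'=(S_0',\dots,S_N')$ a \emph{supersolution} if it is continuous and bounded below by a tempered function, if $S_0'=0$, $S_N'\ge W_N$ and $S_k'\ge W_k$ on $\partial\Omega$, and if for $1\le k<N$ the function $\cL(S_k'-W_k)$ is continuous and at least $\kappa\fp(2S_k'-S_{k-1}'-S_{k+1}')$. Every supersolution satisfies $S'\ge S$. Indeed, let $z=S-S'$. At an index where $z_k$ is positive and maximal, we have $g_k\ge2S_k'-S_{k-1}'-S_{k+1}'$, and so $\cL z_k\le0$. By Kato's inequality, $\max(0,z_1,\dots,z_{N-1})$ is a subsolution, so it vanishes.

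In particular $V^\kappa$ is unique and increases with $\kappa$. If $|w_i-w_i'|\le\delta\omega$ for all $i$, then $W_k+V_k'+2\delta\psi_k\omega$ is a supersolution for $w$. Hence
\begin{equation}\label{lip}
|V_k-V_k'|\le2\delta\psi_k\omega,\qquad|u_i-u_i'|\le N^2\delta\omega .
\end{equation}
Since $\fp$ is convex, an average of solutions $S$ is a supersolution for the average free field. So $S$ is convex in $w$. If the partial sums of the forces increase, then the new solution is a supersolution for the old problem. If $h_1\ge0$ is added to the top force, then $S_k+\mathbf 1_{k\ge1}Gh_1$ is a supersolution for the new problem. So parts (1), (2) and (3) of Lemma \ref{basic} hold for each $\kappa$.

\subsection{Proof of Lemma \ref{basic}}

First suppose $w$ is the restriction of a smooth compactly supported function. Comparison with $C\psi_k(1+|x|^2)^{-1/2}$ shows that $V^\kappa$ decays at infinity. So $M=\sup_{k,x}\nu_k(x)/\psi_k$, if positive, is attained at an interior point $(k,x)$. There $g_k$ has a negative minimum, so
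\[
0\ge\cL g_k=\cL(w_k-w_{k+1})+(\sR\nu)_k\ge\cL(w_k-w_{k+1})+M .
\]
Thus, uniformly in $\kappa$,
\begin{equation}\label{nubound}
\nu_k\le2\psi_k\max_i\|\cL w_i\|_\infty .
\end{equation}
It follows that $g_k\ge-\delta_\kappa$, where $\delta_\kappa\to0$. Then $W_k+V_k^\kappa+\delta_\kappa\psi_k$ has nonnegative gaps, so it is a supersolution for every $\kappa'$. Hence $V^\kappa\le V^{\kappa'}\le V^\kappa+\delta_\kappa\psi$ for $\kappa'\ge\kappa$, and $V^\kappa$ converges uniformly.

Any free field can be approximated in the norm $\sup|w|/\omega$ by smooth compactly supported ones that are ordered on $\partial\Omega$. So by \eqref{lip}, $V^\kappa$ converges in this norm for every $w$ and every weight. The limit is continuous and tempered, and it has nonnegative gaps. The measures $\cL V_k$ are nonnegative and vanish on $\{g_k>0\}$. This proves existence. Parts (1), (2) and (3) and the bound \eqref{lip} pass to the limit. Part (4) follows from \eqref{nubound} by approximating $f$ with smooth functions.

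For uniqueness, let $z=S-S'$ for two ensembles with the same free field. Then $z_0=z_N=0$. Suppose $z_k-\varepsilon\psi_k\omega$ has a positive maximum at $(k,x)$. Then $g_k(x)>g_k'(x)\ge0$, so $\nu_k$ vanishes near $x$, and this function is a subsolution there. By the strong maximum principle, its set of maximizers is open in $\R^3$. That set is also compact and nonempty, which is a contradiction. So $z\le0$, and $z=0$ by symmetry. \qed

\subsection{Proof of Lemma \ref{two}}

We first consider the penalized systems, with the same $\kappa$. Let $\mu_k=\nu_k-\nu_k'$, $d_k=g_k'-g_k$ and $\theta=m'^2-m^2$. On $O$,
\[
(\Delta-m^2)d_k=(\sR\mu)_k+\theta g_k',\qquad\cL v_i=\theta u_i'+\mu_i-\mu_{i-1}.
\]
Since $\fp$ is nonincreasing, $\mathbf 1_{d_k>0}\,\mu_k=(\mu_k)_+$. So Kato's inequality gives
\[
(\Delta-m^2)(d_k)_+\ge(\sR\mu_+)_k-\theta(g_k')_- .
\]
Apply the nonnegative matrix $\sR^{-1}$. This gives \eqref{kato}, with an error that tends to zero locally uniformly as $\kappa\to\infty$.

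Next, $\sum_iv_i(\mu_i-\mu_{i-1})=-\sum_k\mu_kd_k\le0$. So $v\cdot\cL v\le\theta\,u'\cdot v$. This is \eqref{energy}, and with Kato's inequality for the norm it gives \eqref{norm}. By \eqref{energy}, $v$ is bounded in $H^1_{\mathrm{loc}}$ uniformly in $\kappa$. All three inequalities pass to the limit, by locally uniform convergence and by weak lower semicontinuity of $(\cdot)_+$ and $|\nabla\cdot|^2$. \qed

\section{Proof of Proposition \ref{dr}}\label{a:dr}

We use the following theorem of Albeverio, De Vecchi and Gubinelli, rescaled to our normalization of the noise.

\begin{thm}[{\cite[Theorem 4]{ADG20}}]\label{adg}
Let $\mu>0$. Let $\mathcal V:\R^n\to(0,\infty)$ be smooth and convex, and suppose that it and its first two derivatives grow at most exponentially. Let $\zeta$ be a vector of $n$ independent white noises of variance $8\pi$ on $\R^2$. Then $(\mu^2-\Delta)y+\nabla\mathcal V(y)=\zeta$ has a strong solution, unique in a weighted space of continuous functions. For every $z\in\R^2$, the vector $y(z)$ has density proportional to $\exp(-\frac12(\frac12\mu^2|y|^2+\mathcal V(y)))$.
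\end{thm}

Consider the slab $\Sigma_L$ with mass $m\ge0$, and write its points as $(t,z)$. Add to the random free field a smooth deterministic function $\varphi(t)$ whose values at $0$ and $L$ are strictly ordered. Write the penalized ensemble as $\varphi+y$. Then
\[
\cL y+\nabla B(\varphi+y)=\xi,\qquad B(u)=\kappa\sum_k\int_{u_k-u_{k+1}}^\infty\fp(s)\,ds .
\]
The function $B$ is convex and has Lipschitz gradient. By \eqref{lip}, $y$ is stationary in $z$ and has finite moments.

Let $\Pi_K$ be the projection onto the first $K$ sine modes in $t$. The equation
\[
\cL y^K+\Pi_K\nabla B(\varphi+y^K)=\Pi_K\xi
\]
has the form of Theorem \ref{adg}, with $n=NK$ and $\mu^2=m^2+\pi^2/L^2$. So $y^K(\cdot,z)$ has the law of $\Pi_KX$ reweighted by $\exp(-\frac12\int B(\varphi+\Pi_KX)\,dt)$. Here $X$ consists of $N$ independent Gaussian bridges with covariance $2(m^2-\partial_t^2)^{-1}$.

Let $d=y^K-\Pi_Ky$, and let $\|\cdot\|_2$ be the norm in $L^2(0,L)$. Kato's inequality in $z$ and the monotonicity of $\nabla B$ give
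\[
(\mu^2-\Delta_z)\|d\|_2\le\big\|\nabla B(\varphi+y)-\nabla B(\varphi+\Pi_Ky)\big\|_2\le C_\kappa\|y-\Pi_Ky\|_2 .
\]
The function $z\mapsto\E\|d\|_2$ is bounded. So the maximum principle gives $\mu^2\E\|d\|_2\le C_\kappa\E\|y-\Pi_Ky\|_2$, which tends to zero as $K\to\infty$. Hence $y(\cdot,z)$ has the law of $X$ reweighted by $\exp(-\frac12\int B(\varphi+X)\,dt)$.

Letting $\kappa\to\infty$, the ensemble on a perpendicular segment has the law of $\varphi+X$ conditioned to be ordered. Now let $\varphi$ tend to the solution of $(m^2-\partial_t^2)\varphi=(F,0,\dots,0)$ with zero boundary values. The ensemble converges by \eqref{lip}. By the Cameron--Martin and Karlin--McGregor formulas, the conditioned bridges converge to the eigenvalue process of a Hermitian Ornstein--Uhlenbeck bridge, reweighted by $\exp(\frac F2\int X_1)$; see \cite{Gra99}. For $m=0$ this proves (2).

For (1), take $F=0$ and $m=b^{-2}$, center the slab at the origin, and let $L\to\infty$. The Hermitian bridge converges to the stationary Hermitian Ornstein--Uhlenbeck process, whose eigenvalues have the law of $b\lambda(t/b^2)$. Let $u^L$ be the slab ensemble and $\omega$ a weight on $\R^3$. By \eqref{norm} and the maximum principle, $|u^L-u^{(b)}|$ is at most $\omega$ times the supremum of $|u^{(b)}|/\omega$ over the faces of the slab. This tends to zero because $u^{(b)}$ is tempered. So (1) holds for one line, and it holds for every line by Euclidean invariance.

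Finally, the law of $y^K(\cdot,z)$ is a log-concave perturbation of a Gaussian whose increments have variance at most $2|t-s|$. The same is true of all its exponential tilts. So the Brascamp--Lieb inequality \cite{BL76} gives the bound in (3) for $y^K$. This bound is preserved under the limits above. \qed

\end{document}
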